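\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{assump}{Assumption}

\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Reg}{Reg}

\title{A Cube-Root Law for Efficient Online Linear Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Online linear optimization (OLO) is the basic model of sequential decision making over a convex set. For any symmetric action and reward sets in $\bbR^d$, the minimax regret can be attained up to a constant factor, but the known construction takes time exponential in $d$. We determine how much is lost by insisting on polynomial time when the sets are given by optimization oracles. First, we give a polynomial-time learner whose regret is at most $O(d^{1/3})$ times the minimax regret, on every instance and at every horizon. This improves on the factor of roughly $d^{1/2}$ given by general-purpose efficient methods. Second, we prove that the factor $d^{1/3}$ is necessary up to logarithms, and that a constant factor requires $\exp(\Omega(d/\log d))$ oracle calls. When a volumetric spanner of the reward set is known, the optimal exponent is $1/4$. Finally, if one-way functions exist, a polynomial gap persists for an explicit family of sets with polynomial-time linear optimization.
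\end{abstract}

\noindent{\it Keywords:} Computational--Statistical Gap; Follow the Perturbed Leader; Minimax Regret; Oracle Complexity.

\section{Introduction}

Prediction with expert advice, online routing, and online matrix prediction are all instances of one repeated game. In each of $T$ rounds, a learner selects an action $x_t$ from a convex set $\cX\subset\bbR^d$, an adversary selects a reward vector $y_t$ from a convex set $\cY\subset\bbR^d$, and the learner earns $\ip{x_t}{y_t}$. Performance is measured by regret, the shortfall relative to the best fixed action in hindsight. The smallest regret that can be guaranteed, denoted $V_T$, depends strongly on the geometry of the two sets. For payoffs of unit size and long horizons, it can be of order $\sqrt{T}$ or as large as $\sqrt{dT}$.

The statistical side of this game is well understood. \citet{sst} showed that mirror descent with a suitable regularizer is always nearly minimax. \citet{gsj} removed the remaining logarithmic factors and gave an algorithm that constructs the regularizer from oracles for $\cX$ and $\cY$. Their construction takes time exponential in $d$. They also proved that checking the strong convexity of a regularizer is NP-hard. However, a learner does not have to verify a regularizer, or even use one. This leaves open the basic question: \emph{can near-minimax regret always be attained in polynomial time when linear optimization over the two sets is easy, and if not, how close can one get?}

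Existing results leave a wide range of possible answers. Barrier methods and continuous exponential weights are efficient and have regret $O(\sqrt{dT\log T})$ \citep{ahr,nr,be}, which is within a factor $O(\sqrt{d\log T})$ of $V_T$. On the negative side, \citet{hk} showed that an oracle-based learner needs time about $\sqrt{N}$ to compete with $N$ experts. Since $N$ is the dimension of the corresponding linear game, their bound does not exclude time polynomial in $d$. The cryptographic separation of \citet{blum} likewise concerns a domain of exponential size. The oracle lower bounds of \citet{bln} apply to polynomial-time algorithms over convex bodies, but they concern quadratic maximization and not regret.

We show that the answer is a factor of $d^{1/3}$, up to logarithms. There are three parts to this work: (1) a learner that makes one oracle call per round after polynomial-time preprocessing and has regret at most $160\,d^{1/3}V_T$; (2) an unconditional lower bound of the same order, up to logarithms, for every learner that makes polynomially many oracle calls; and (3) two extensions, which give the exponent $1/4$ for reward sets with a known spanner and a polynomial gap for explicit sets. We know of no earlier general guarantee with exponent below $1/2$, and of no earlier lower bound that excludes a constant factor for all polynomial-time learners.

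Several ingredients are classical. Our learner is a perturbed leader \citep{hannan,kv}, analyzed through a smoothed potential as in \citet{alst}. Its initial covariance is the $\ell$-position of $\cX$ \citep{lewis,ftj}, and it tracks a determinant as in linear bandits \citep{aps}. The new point is that the minimax regret itself limits how often that determinant can double. The lower bounds use a chain of hidden random directions, as in parallel convex optimization \citep{nem,bjlls}, and the block amplification familiar from agnostic online learning \citep{bps}. The explicit family adapts the one-way sequences of \citet{blum}.

Section~\ref{sec:model} defines the game and the computational model. Section~\ref{sec:method} constructs the learner, and Section~\ref{sec:theory} states the upper and lower bounds. Section~\ref{sec:discussion} discusses what remains open.

\section{Online Linear Optimization with Oracles}\label{sec:model}

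We write $|\cdot|$ for the Euclidean norm, $\bbB$ for its unit ball, and $Z$ for a standard Gaussian vector in $\bbR^d$. The support function of the action set is $h(g)=\max_{x\in\cX}\ip{x}{g}$. For a positive semidefinite matrix $A$, the corresponding Gaussian width is
\[
W(A)=\bbE\, h(A^{1/2}Z).
\]
Because $h$ is a norm, $W(c^2A)=cW(A)$ for $c>0$ and $W(A+A')\le W(A)+W(A')$. Logarithms are natural. All proofs are collected in Appendix~\ref{sec:proofs}.

\subsection{The Game}

An instance is a pair of compact convex sets $\cX,\cY\subset\bbR^d$, both symmetric about the origin. In round $t$, the players choose $x_t\in\cX$ and $y_t\in\cY$ simultaneously, and each then observes the other's choice. Both may randomize and adapt to the past, and both know $T$. The regret and the minimax regret are
\[
\Reg_T=h\Big(\sum_{t=1}^T y_t\Big)-\sum_{t=1}^T\ip{x_t}{y_t},
\qquad
V_T=\inf_{\text{learner}}\ \sup_{\text{adversary}}\ \bbE\Reg_T .
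\]
The infimum places no limit on computation. We call $\rho=V_T/\sqrt T$ the \emph{rate} of the instance. Two normalizations are in force throughout.

\begin{assump}[Payoffs of unit size]\label{as:scale}
$1\le \max_{x\in\cX,\,y\in\cY}\ip{x}{y}\le 2$.
\end{assump}

\begin{assump}[Known radii]\label{as:radii}
Both sets contain $R^{-1}\bbB$ and are contained in $R\,\bbB$, for a known $R\ge1$.
\end{assump}

Assumption~\ref{as:scale} is the usual convention that the scale of the payoffs is known. The constant $R$ affects only the running time, and only through $\log R$. The following standard cases, with $T\ge d\ge2$, show the range of possible rates.

{\bf Example 1} (Euclidean Balls). If $\cX=\cY=\bbB$, then $\rho$ is of order one.

{\bf Example 2} (Experts). If $\cX$ is the $\ell_1$ ball and $\cY$ is the cube, then $\rho$ is of order $\sqrt{\log d}$.

{\bf Example 3} (Unrelated Coordinates). If $\cX$ is the cube and $\cY$ is the $\ell_1$ ball, then $\rho$ is of order $\sqrt d$.

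\subsection{The Computational Model}

A learner is given $d$, $T$, $R$, and a \emph{linear optimization oracle} for each set. On input $g\in\bbR^d$, such an oracle returns a point of the set that maximizes $\ip{\cdot}{g}$. For the upper bounds, an oracle call, a real arithmetic operation, and a Gaussian draw each take unit time. The oracle lower bounds count only oracle calls, including those made before the first round, and allow unlimited computation otherwise. Weak membership and weak separation oracles can be simulated with polynomially many optimization calls \citep[Chapter~4]{gls}, so the lower bounds extend to them.

\section{A Perturbed Leader with a Growing Covariance}\label{sec:method}

A perturbed leader plays the best response to the cumulative reward plus Gaussian noise. The noise must be large in the directions of the reward vectors, so that play is stable, and it must have small Gaussian width, so that play is not distorted. The difficulty is that an oracle for $\cY$ need not reveal the relevant directions. We therefore start from a covariance fitted to $\cX$ and enlarge it when a reward vector falls outside it.

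\subsection{The Initial Covariance}

The rate enters our analysis only through the following bound.

\begin{proposition}[The Rate Controls Gaussian Widths]\label{prop:width}
We have $\rho\ge 1/\sqrt2$. Moreover, for any $D\le T$ and $y_1,\dots,y_D\in\cY$,
\[
W\Big(\sum_{i=1}^D y_iy_i^\top\Big)\le 4\rho\sqrt D .
\]
\end{proposition}

As the initial covariance, we take one of nearly maximal determinant among those of width at most one.

\begin{proposition}[The Initial Covariance is Computable]\label{prop:position}
There is a randomized algorithm, running in time polynomial in $d$, $\log R$ and $\log T$, that returns a positive definite matrix $A_*$ with the following property. With probability at least $1-1/T$, we have $W(A_*)\le1$ and
\begin{equation}\label{eq:maxdet}
\log\det A\le \log\det A_*+1+2d\log W(A)\qquad\text{for all } A\succ0 .
\end{equation}
\end{proposition}

Inequality (\ref{eq:maxdet}) says that a covariance cannot gain much volume relative to $A_*$ without gaining width.

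\subsection{The Learner}

The learner runs in phases. Each phase has a budget $K$, which is both the width allowed for its initial covariance and the number of updates allowed.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
{\bf Algorithm 1.} Compute $A_*$ and set $K=4$.
\begin{enumerate}
\item Start a phase by setting $S=0$, $A=K^2A_*$ and $\gamma=\sqrt{T/K}$.
\item In round $t$, draw a fresh $Z$ and play the point $x_t$ returned by the oracle for $\cX$ on input $S+\gamma A^{1/2}Z$.
\item Observe $y_t$ and replace $S$ by $S+y_t$. If $y_t^\top A^{-1}y_t>1$, replace $A$ by $A+y_ty_t^\top$. We call this an \emph{update}.
\item If the phase has had $K$ updates, double $K$ and go to step 1. Otherwise, go to step 2.
\end{enumerate}
\end{minipage}}
\end{center}

The algorithm does not know $\rho$ and never calls the oracle for $\cY$. Each update at least doubles $\det A$, while Proposition~\ref{prop:width} shows that the updates add little width. These two facts conflict with (\ref{eq:maxdet}) once the budget is large.

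\begin{proposition}[Large Budgets Are Never Exhausted]\label{prop:updates}
Suppose that $W(A_*)\le1$ and (\ref{eq:maxdet}) holds. If a phase with budget $K$ has $K$ updates, then $K\le(19\,d\rho)^{2/3}$.
\end{proposition}

\section{Theoretical Results on Efficient Regret}\label{sec:theory}

\subsection{General Instances}

A phase with budget $K$ costs $O(\sqrt{KT})$ regret, so Proposition~\ref{prop:updates} yields our upper bound.

\begin{theorem}[Efficient Regret Grows as a Cube Root]\label{thm:upper}
Under Assumptions~\ref{as:scale} and \ref{as:radii}, for every $T\ge1$ and every adversary, Algorithm~1 satisfies
\[
\bbE\Reg_T\le 125\,(d\rho)^{1/3}\sqrt T .
\]
\end{theorem}

The next theorem shows that this dependence on both $d$ and $\rho$ is optimal up to logarithms. For a learner that makes at most $Q\ge1$ oracle calls in total, put
\begin{equation}\label{eq:m}
m=4\log(1600\,dQT).
\end{equation}

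\begin{theorem}[The Cube Root is Necessary]\label{thm:lower}
Let $T\ge d\ge2$ and $\sqrt{\log d}\le\rho_0\le\sqrt{d/m}$. For every learner that makes at most $Q$ oracle calls, there are an instance satisfying Assumptions~\ref{as:scale} and \ref{as:radii} with $R=d$, oracles for it, and a fixed reward sequence such that
\[
V_T\le4\rho_0\sqrt T
\qquad\text{and}\qquad
\bbE\Reg_T\ge\frac1{30}\Big(\frac{d\rho_0}{m}\Big)^{1/3}\sqrt T .
\]
\end{theorem}

The hard action set contains a path of $k$ hidden spikes that forks at each step. One branch of each fork continues and the other ends. A learner who knew the set would face only $O(k)$ experts. To conceal which branch continues, we surround the nodes by balls whose radii decrease along the path. These balls would make the game statistically hard, so we cut them by hidden slabs, which typical queries do not detect. The resulting rate is about $k^{3/2}m/d+\sqrt{\log k}$, while a learner with few oracle calls has regret of order $\sqrt{kT}$.

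\begin{corollary}[The Optimal Approximation Factor]\label{cor:ratio}
Algorithm~1 has $\bbE\Reg_T\le160\,d^{1/3}V_T$ on every instance. Conversely, if $T\ge d\ge2$ and $m\le d/\log d$, every learner with at most $Q$ oracle calls has
\[
\bbE\Reg_T\ge\frac1{120}\Big(\frac{d}{m\log d}\Big)^{1/3}V_T
\]
on some instance.
\end{corollary}

For $Q$ and $T$ polynomial in $d$, the two bounds differ by a factor $O(\log^{2/3}d)$. The corollary also shows that a constant factor at a polynomial horizon $T\ge d$ requires $Q=\exp(\Omega(d/\log d))$. Thus the preprocessing of \citet{gsj} cannot be made polynomial by any method.

\subsection{Reward Sets with a Known Spanner}

In many applications the reward set is simple. A list $v_1,\dots,v_N\in\cY$ is a \emph{volumetric spanner} \citep{hazankarnin} if $A=\sum_iv_iv_i^\top$ is invertible and $y^\top A^{-1}y\le1$ for all $y\in\cY$. For example, split the coordinates into $k$ blocks, write $y^{(j)}$ for the $j$-th block of $y$, and let
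\begin{equation}\label{eq:group}
\cY_k=\Big\{y:\ \sum_{j=1}^k|y^{(j)}|\le1\Big\}.
\end{equation}
The $d$ coordinate vectors form a volumetric spanner of $\cY_k$.

\begin{theorem}[A Known Spanner Gives the Exponent $1/4$]\label{thm:spanner}
\leavevmode
\begin{enumerate}
\item[(a)] Given a volumetric spanner of size $N\le T$, a learner with one oracle call per round attains $\bbE\Reg_T\le7N^{1/4}V_T$.
\item[(b)] Let $T\ge d\ge m$ and $k=\lfloor\sqrt{d/m}\rfloor$, and use blocks of nearly equal size. For every learner with at most $Q$ oracle calls, there is an instance with $\cY=\cY_k$ on which
\[
\bbE\Reg_T\ge\frac{(d/m)^{1/4}}{120\sqrt{\log d}}\,V_T .
\]
\end{enumerate}
\end{theorem}

Part (a) is a geometric version of the perturbed-leader bound of \citet{sks} for a known set of contexts. Part (b) shows that its exponent cannot be improved. The difference between $1/4$ and $1/3$ is therefore the cost of having to discover the reward set.

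\subsection{Explicit Instances}

One may ask whether the gap disappears when the learner can inspect a program for the sets. It does not, under a standard assumption. Here polynomial time has its usual bit-complexity meaning.

\begin{theorem}[The Gap Persists Without Oracles]\label{thm:explicit}
Assume that there is a one-way function secure against polynomial-size circuits, and fix $\epsilon\in(0,1/6)$. For all large $q$ that are powers of four, there is a set $\cX_q\subset\bbR^d$, with $d=q^3$, such that:
\begin{enumerate}
\item[(a)] The pair $(\cX_q,\cY_q)$ satisfies Assumptions~\ref{as:scale} and \ref{as:radii}. One algorithm solves linear optimization over all the sets $\cX_q$ in time polynomial in $d$, the input length, and the number of bits of accuracy.
\item[(b)] For every polynomial-time learner and every polynomially bounded horizon $T\ge q$, when $q$ is large enough, some reward sequence forces $\bbE\Reg_T\ge d^{1/6-\epsilon}V_T$.
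\end{enumerate}
\end{theorem}

The sets $\cX_q$ contain no secret, and the learner may be designed specifically for them. Only the adversary's reward sequence depends on a secret key.

\section{Discussion}\label{sec:discussion}

We have shown that tractable linear optimization does not make minimax online learning tractable. With oracle access, the best polynomial-time guarantee is $(d\rho)^{1/3}\sqrt T$ up to logarithms, in place of the minimax value $\rho\sqrt T$. The two agree when $\rho$ is of order $\sqrt d$, and they are furthest apart on the statistically easiest instances.

Some gaps remain. We have not determined the logarithmic factors in Corollary~\ref{cor:ratio}. For explicit sets with reward set $\cY_q$, our lower bound has exponent $1/6$ and the upper bound has exponent $1/4$. The loss comes from the correlation at which we can list decode efficiently. Finally, our hard sets are built for the purpose. It would be interesting to know whether a polynomial gap occurs for polytopes given by a short list of inequalities.

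\clearpage
\appendix

\section{Proofs of Main Results}\label{sec:proofs}

Section~\ref{sec:props} proves the three propositions. Sections~\ref{sec:upper} and \ref{sec:lower} prove the upper and lower bounds. The two lemmas shared by all the lower bounds are in Section~\ref{sec:aux}.

\subsection{Proofs of Propositions \ref{prop:width}, \ref{prop:position}, and \ref{prop:updates}}\label{sec:props}

\begin{proof}[Proof of Proposition~\ref{prop:width}]
Fix $j\le T$ and $y_1,\dots,y_j\in\cY$, and let $n=\lfloor T/j\rfloor\ge T/(2j)$. Consider the adversary that plays each $y_i$ for $n$ rounds with independent uniform signs and plays zero afterwards. Every learner earns zero in expectation, so $V_T\ge\bbE h(\sum_i\Sigma_iy_i)$, where the $\Sigma_i$ are independent sums of $n$ signs.

In distribution, $\Sigma_i=\varepsilon_i|\Sigma_i|$ with independent uniform signs $\varepsilon_i$. Also $\bbE|\Sigma_i|\ge\sqrt{n/2}$ by the Khinchin inequality \citep{szarek}. Jensen's inequality gives
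\[
V_T\ge\sqrt{n/2}\ \bbE h\Big(\sum_{i=1}^j\varepsilon_iy_i\Big).
\]
Taking $j=1$ and using Assumption~\ref{as:scale} gives $\rho\ge1/\sqrt2$. For general $j$, we obtain
\begin{equation}\label{eq:rad}
\bbE h\Big(\sum_{i=1}^j\varepsilon_iy_i\Big)\le2\rho\sqrt j .
\end{equation}

Now let $z_1,\dots,z_D$ be independent standard normal variables, and let $N_a=\#\{i:|z_i|>a\}$, so that $\bbE N_a\le De^{-a^2/2}$. We have
\[
\sum_iz_iy_i=\int_0^\infty\sum_{i:|z_i|>a}\operatorname{sign}(z_i)\,y_i\,da .
\]
Condition on the magnitudes $|z_i|$ and apply (\ref{eq:rad}). This yields
\[
W\Big(\sum_iy_iy_i^\top\Big)\le2\rho\int_0^\infty\bbE\sqrt{N_a}\,da
\le2\rho\sqrt D\int_0^\infty e^{-a^2/4}\,da=2\sqrt\pi\,\rho\sqrt D ,
\]
and $2\sqrt\pi<4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:position}]
For a symmetric matrix $M$, let $\Psi(M)=\bbE h(MZ)$. This is a norm, and $\Psi(M)=W(M^2)$. Let $M_*$ maximize $\det M$ over $\{M\succeq0:\Psi(M)\le1\}$. Set $\delta=1/(30d)$, draw independent copies $Z_1,\dots,Z_N$ of $Z$, and put $\hat\Psi(M)=N^{-1}\sum_ih(MZ_i)$.

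The map $z\mapsto h(Mz)$ has Lipschitz constant $\max_{x\in\cX}|Mx|$. This is at most $\sqrt{\pi/2}\,\Psi(M)$, because $\Psi(M)\ge\bbE|\ip{Mx}{Z}|$ for every $x\in\cX$. Gaussian concentration therefore gives, for each fixed $M$,
\[
\bbP\big(|\hat\Psi(M)-\Psi(M)|>\delta\Psi(M)\big)\le2e^{-N\delta^2/\pi}.
\]
The unit sphere of $\Psi$ has a $\delta$-net with at most $(3/\delta)^{d^2}$ points. Hence, for some $N$ polynomial in $d$ and $\log T$, with probability at least $1-1/T$ we have $|\hat\Psi-1|\le\delta$ on the net. On this event, the maximum $a$ of the seminorm $\hat\Psi$ over the sphere satisfies $a\le1+\delta+\delta a$, and its minimum is at least $1-\delta-\delta a$. It follows that
\begin{equation}\label{eq:saa}
(1-3\delta)\Psi(M)\le\hat\Psi(M)\le(1+3\delta)\Psi(M)\qquad\text{for all }M .
\end{equation}

Let $\mu=\delta/(R\sqrt d)$ and consider the concave program
\[
\text{maximize }\log\det M\quad\text{subject to}\quad M\succeq\mu I,\quad\hat\Psi(M)\le1-3\delta .
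\]
A value and a subgradient of $\hat\Psi$ cost $N$ oracle calls. Assumption~\ref{as:radii} gives
\[
\sqrt{2/\pi}\,R^{-1}\|M\|_{\rm op}\le\Psi(M)\le R\sqrt d\,\|M\|_{\rm op}.
\]
Under (\ref{eq:saa}), the feasible set therefore has inner and outer radii, and the objective has a Lipschitz constant, whose logarithms are $O(\log(2dR))$ in absolute value. The ellipsoid method \citep{gls} returns a feasible $\hat M$ within $1/5$ of the optimum in polynomial time. We output $A_*=\hat M^2$. If the method finds no feasible point within this time, we output the identity.

By (\ref{eq:saa}), $W(A_*)\le1$. The matrix $(1-7\delta)M_*+\mu I$ has $\Psi$-norm at most $1-6\delta$, so it is feasible. Therefore
\[
\log\det\hat M\ge\log\det M_*+d\log(1-7\delta)-\tfrac15\ge\log\det M_*-\tfrac12 .
\]
Finally, for any $A\succ0$, the matrix $A^{1/2}/W(A)$ has $\Psi$-norm one, so its determinant is at most $\det M_*$. This gives (\ref{eq:maxdet}).
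\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:updates}]
Let $A$ be the covariance after the $K$-th update of the phase, and note that $K\le T$. An update multiplies the determinant by one plus the quantity tested in step 3, and so by more than two. Hence
\[
\log\det A\ge K\log2+2d\log K+\log\det A_* .
\]
Subadditivity and Proposition~\ref{prop:width} give $W(A)\le K+4\rho\sqrt K$. Substituting both bounds into (\ref{eq:maxdet}), we obtain
\[
K\log2\le1+2d\log\Big(1+\frac{4\rho}{\sqrt K}\Big)\le1+\frac{8d\rho}{\sqrt K}.
\]
Since $K\ge4$, we have $K\log2-1\ge0.44K$. Thus $K^{3/2}\le19\,d\rho$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:upper} and Theorem~\ref{thm:spanner}(a)}\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Suppose first that $A_*$ has the properties in Proposition~\ref{prop:position}. Consider a phase with budget $K$, and let $x(g)$ be the oracle's answer to $g$. Define
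\[
\Phi(S,A)=\bbE h(S+\gamma A^{1/2}Z),\qquad \bar x(S,A)=\bbE\,x(S+\gamma A^{1/2}Z).
\]
The noise is fresh in each round, so the expected regret is unchanged if we replace each $x_t$ by its conditional mean $\bar x_t=\bar x(S,A)$. We bound the regret of the $\bar x_t$ on an arbitrary reward sequence.

For $y\in\cY$, we have $h(g+y)-h(g)\le\ip{x(g+y)}{y}$, and the function $g\mapsto\ip{x(g)}{y}$ takes values in $[-2,2]$. Therefore
\begin{equation}\label{eq:step}
\Phi(S+y,A)-\Phi(S,A)\le\ip{\bar x(S+y,A)}{y}\le\ip{\bar x(S,A)}{y}+4\Delta,
\end{equation}
where $\Delta$ is the total variation distance between $N(S,\gamma^2A)$ and $N(S+y,\gamma^2A)$. Pinsker's inequality gives $\Delta\le(y^\top A^{-1}y)^{1/2}/(2\gamma)$. So the last term of (\ref{eq:step}) is at most $2/\gamma$ in a round without an update, and at most $4$ in a round with one.

An update adds $\gamma zy$ to the noise, with $z$ an independent standard normal variable. It thus raises $\Phi$ by at most $\gamma h(y)\bbE|z|\le2\gamma$.

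At the start of the phase, $\Phi=\gamma W(K^2A_*)\le\gamma K$. At the end, $\Phi\ge h(S)$ by Jensen's inequality. There are at most $\min(K,T)$ updates. Summing over the phase, we get
\[
h\Big(\sum_{t\in\text{phase}}y_t\Big)-\sum_{t\in\text{phase}}\ip{\bar x_t}{y_t}
\le\gamma K+\frac{2T}{\gamma}+2\gamma K+4\min(K,T)\le9\sqrt{KT}.
\]

Since $h$ is subadditive, the total regret is at most the sum of these bounds. By Proposition~\ref{prop:updates} and $\rho\ge1/\sqrt2$, the last budget is at most $2(19\,d\rho)^{2/3}$. The sum is therefore at most
\[
\frac{9\sqrt2\,(19\,d\rho)^{1/3}}{1-2^{-1/2}}\sqrt T\le117\,(d\rho)^{1/3}\sqrt T .
\]
The preprocessing fails with probability at most $1/T$, and the regret never exceeds $4T$. This adds at most $4\le5(d\rho)^{1/3}\sqrt T$ to the expectation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spanner}(a)]
Run a single phase with $A=\sum_iv_iv_i^\top$ and $\gamma=\sqrt T/N^{1/4}$. No update occurs, and $W(A)\le4\rho\sqrt N$ by Proposition~\ref{prop:width}. The preceding argument gives
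\[
\bbE\Reg_T\le4\gamma\rho\sqrt N+\frac{2T}{\gamma}=(4\rho+2)N^{1/4}\sqrt T\le7N^{1/4}V_T ,
\]
where the last step uses $\rho\ge1/\sqrt2$.
\end{proof}

\subsection{Proofs of the Lower Bounds}\label{sec:lower}

All three lower bounds use the same adversary. It is specified by orthonormal vectors $u_1,\dots,u_k\in\cY$, with $k\le T$, and signs $s_1,\dots,s_k$. Put
\[
n=\lfloor T/k\rfloor,\qquad\beta=\frac1{8\sqrt n}.
\]
The first $nk$ rounds are divided into $k$ \emph{stages} of length $n$. In stage $j$ the reward is $y_t=\xi_tu_j$, where the coins $\xi_t\in\{\pm1\}$ are drawn independently with mean $\beta s_j$. Any remaining rewards are zero. Preprocessing is counted as part of stage 1.

The action sets are built from the vectors
\begin{equation}\label{eq:z}
z_{j,\sigma}=\sum_{l<j}s_lu_l+\sigma u_j,\qquad1\le j\le k,\quad\sigma\in\{\pm1\}.
\end{equation}
Each action set contains $z_{k,s_k}$, which earns $\beta nk$ in expectation. We will show that the learner earns at most $\frac38\beta nk+\frac1{200}$ in expectation. Since $n\ge T/(2k)$, this implies
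\begin{equation}\label{eq:final}
\bbE\Reg_T\ge\frac5{64}\sqrt{\frac{kT}2}-\frac1{200}\ge\frac{\sqrt{kT}}{20}.
\end{equation}
The instance and the rewards are independent of the learner's randomness. By averaging, (\ref{eq:final}) then holds for some fixed instance and some fixed reward sequence.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\eta=\sqrt{m/d}$ and $k=\lfloor(d\rho_0/m)^{2/3}\rfloor$. We have $m>29$ and $d/m\ge\rho_0^2\ge\log d$. It follows that $2\le k\le d/m$, and in particular that $k\eta^2\le1$.

\emph{The instance.} Let $u_1,\dots,u_k$ be a uniformly random orthonormal system, and let $s_1,\dots,s_k$ be independent uniform signs. Define
\begin{align*}
\cY&=\conv\big(\eta\bbB\cup\{\pm u_1,\dots,\pm u_k\}\big),\\
\cE&=\{w\in\bbB:\ |\ip{w}{u_l}|\le\eta\text{ for all }l\le k\},\\
\cX&=\conv\bigcup_{1\le j\le k}\ \bigcup_{\sigma,\tau\in\{\pm1\}}\big(\tau z_{j,\sigma}+(k-j)\eta\,\cE\big).
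\end{align*}
We call the $4k$ sets in the last union \emph{pieces}, and we call $j$ the \emph{depth} of a piece.

For $y\in\cY$, we have $|\ip{z_{j,\sigma}}{y}|\le\max(1,\eta\sqrt k)=1$, and $|\ip{w}{y}|\le\eta$ for all $w\in\cE$. The payoffs are thus at most $1+k\eta^2\le2$, and the value one is attained. This verifies Assumption~\ref{as:scale}. Also $\eta^2\bbB\subset\cX\subset2\sqrt k\,\bbB$ and $\eta\bbB\subset\cY\subset\bbB$, so Assumption~\ref{as:radii} holds with $R=d$.

\emph{The minimax regret.} Use the norm defined by $\|x\|^2=\eta^2|x|^2+\sum_l\ip{x}{u_l}^2$. Then $|\ip{x}{y}|\le\|x\|$ for all $y\in\cY$, and $\|w\|\le\eta\sqrt{k+1}$ on $\cE$. Each piece therefore lies within distance
\[
(k-1)\eta^2\sqrt{k+1}\le k^{3/2}m/d\le\rho_0
\]
of its center. As $4k\le d$, Lemma~\ref{lem:pieces} gives $V_T\le(\rho_0+\sqrt{8\log d})\sqrt T\le4\rho_0\sqrt T$.

\emph{The oracles.} On input $g\ne0$, the oracle for $\cX$ takes the maximizer $w$ of $\ip{\cdot}{g}$ over $\cE$ that has least Euclidean norm. It returns the first best point among the $\tau z_{j,\sigma}+(k-j)\eta w$, in the lexicographic order of $(j,\sigma,\tau)$. The oracle for $\cY$ returns the first best point in the list $\eta g/|g|,u_1,-u_1,\dots,u_k,-u_k$. Both return zero on input zero.

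Let $P_j$ be the orthogonal projection onto the complement of the span of $u_1,\dots,u_j$. Call a query $g$ \emph{typical for stage $j$} if
\[
|\ip{g}{u_l}|\le\eta|P_jg|\qquad\text{for all }l>j .
\]
We claim that the answers to such a query can be computed from $u_1,\dots,u_j$ and $s_1,\dots,s_{j-1}$ alone. For $\cY$ this is clear, because no $\pm u_l$ with $l>j$ beats $\eta g/|g|$.

For $\cX$, let $\cE_j\supset\cE$ be defined like $\cE$ but with only the constraints $l\le j$. Let $w$ be the least-norm maximizer of $\ip{\cdot}{g}$ over $\cE_j$. The set $\cE_j$ depends on $P_jw$ only through the constraint $|w|\le1$. Hence $P_jw$ is a nonnegative multiple of $P_jg$, and it is zero if $P_jg=0$. Typicality now gives $|\ip{w}{u_l}|\le\eta$ for $l>j$. So $w\in\cE$, and $w$ is also the least-norm maximizer over $\cE$. Moreover $\ip{w}{g}\ge|P_jg|$, since $\cE_j$ contains the unit ball of the range of $P_j$.

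Next, let $j'>j$. The difference $z_{j',\sigma}-z_{j,s_j}$ is a signed sum of $u_{j+1},\dots,u_{j'}$, so
\[
\ip{\tau z_{j',\sigma}-\tau z_{j,s_j}}{g}\le(j'-j)\eta|P_jg|\le(j'-j)\eta\ip{w}{g}.
\]
The right side is exactly what the deeper piece loses through its smaller radius. Thus the piece $(j',\sigma,\tau)$ is no better than the piece $(j,s_j,\tau)$, and the oracle selects a piece of depth at most $j$. By (\ref{eq:z}), the ordered list of centers of these pieces involves only $u_1,\dots,u_j$ and $s_1,\dots,s_{j-1}$. This proves the claim.

\emph{The learner's earnings.} Consider a simulated game in which every query in stage $j$, typical or not, is answered by the truncated rule just described. We stop answering after $Q$ queries. The learner's earning in a round of stage $j$ is $a_t\xi_t$, where $a_t$ is $\ip{x_t}{u_j}$ clipped to $[-2,2]$.

In the simulated game, the learner's view during stage $j$ depends on $s_j$ only through the coins of that stage. By Lemma~\ref{lem:guess}, its total expected earning is at most $\frac38\beta nk$.

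Condition on $u_1,\dots,u_j$ and on the simulated view at the time of a query in stage $j$. Each $u_l$ with $l>j$ is then uniform on the unit sphere of a space of dimension $d-j\ge d/2$. The spherical cap bound gives
\[
\bbP\big(|\ip{g}{u_l}|>\eta|P_jg|\big)\le2e^{-(d-j)\eta^2/2}\le2e^{-m/4}.
\]
By a union bound and (\ref{eq:m}), some simulated query is atypical with probability at most $2Qke^{-m/4}\le1/(800T)$. Otherwise the real and simulated games coincide. The total earnings in the two games differ by at most $4T$, so their expectations differ by at most $1/200$.

This establishes (\ref{eq:final}). The theorem follows because $k\ge\frac12(d\rho_0/m)^{2/3}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ratio}]
The bound in Theorem~\ref{thm:upper} equals $125\,d^{1/3}\rho^{-2/3}V_T$, and $\rho^{-2/3}\le2^{1/3}$. For the converse, apply Theorem~\ref{thm:lower} with $\rho_0=\sqrt{\log d}$.
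\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spanner}(b)]
Each block has dimension at least $\lfloor d/k\rfloor\ge km/2$. Let $\eta=k^{-1/2}$. Draw the $u_j$ independently, with $u_j$ uniform on the unit sphere of block $j$, and draw independent uniform signs $s_j$. For $0\le j\le k$, let
\begin{equation}\label{eq:C}
C_j=\{w:\ w^{(l)}=0\text{ for }l\le j,\ \ |w^{(l)}|\le\eta\text{ for }l>j\}.
\end{equation}
Let $\cX$ be the convex hull of the piece $C_0$, of depth zero, and the pieces $\tau z_{j,\sigma}+C_j$ for $1\le j\le k$. The largest payoff is one, and Assumption~\ref{as:radii} holds with $R=d$. Each piece has Euclidean radius at most $\eta\sqrt k=1$, and $\cY_k\subset\bbB$. As $4k+1\le d$, Lemma~\ref{lem:pieces} gives $V_T\le4\sqrt{T\log d}$.

The maximum of $\ip{\cdot}{g}$ over the piece $(j,\sigma,\tau)$ is
\begin{equation}\label{eq:value}
\tau\ip{z_{j,\sigma}}{g}+\eta\sum_{l>j}|g^{(l)}|.
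\end{equation}
The oracle selects the first best piece in lexicographic order. It fills each block $l>j$ with $\eta g^{(l)}/|g^{(l)}|$, or with zero if $g^{(l)}=0$.

Call $g$ typical for stage $j$ if $|\ip{g}{u_l}|\le\eta|g^{(l)}|$ for all $l>j$. By (\ref{eq:value}), no piece $(j',\sigma,\tau)$ with $j'>j$ then beats $(j,s_j,\tau)$. The answer is again determined by $u_1,\dots,u_j$ and $s_1,\dots,s_{j-1}$. In the simulated game, each typicality inequality fails with probability at most $2e^{-(km/2)\eta^2/2}=2e^{-m/4}$. The last part of the proof of Theorem~\ref{thm:lower} applies without change and gives (\ref{eq:final}). Since $k\ge\frac12\sqrt{d/m}$, the stated ratio follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
We use two published results.
\begin{itemize}
\item \emph{Pseudorandom generators} \citep{hill}. Under the assumption, there is a polynomial-time map $G:\{0,1\}^\lambda\to\{0,1\}^\lambda\times\{\pm1\}$ whose output on a uniform input cannot be distinguished from uniform by polynomial-size circuits, except with negligible advantage.
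\item \emph{Weighted list decoding} \citep{gs}. Given integer weights $\omega(a,b)\ge0$ on $\bbF_q^2$, one can list all polynomials $p$ of degree less than $\lambda$ with
\[
\sum_a\omega(a,p(a))>\Big(2\lambda\sum_{a,b}\omega(a,b)^2\Big)^{1/2}
\]
in time polynomial in $q$, $\lambda$ and $\sum_{a,b}\omega(a,b)$.
\end{itemize}

\emph{The instance.} Let $k=q$, $\lambda=\lceil q^\epsilon\rceil$ and $\eta=3\sqrt{\lambda/q}$, which is at most one for large $q$. There are $k$ blocks, each with coordinates indexed by $\bbF_q^2$. For a key $\kappa\in\{0,1\}^\lambda$, let $p_\kappa$ be the polynomial over $\bbF_q$ with coefficient vector $\kappa$, and define the unit vector
\[
c(\kappa)=q^{-1/2}\sum_{a\in\bbF_q}e_{(a,p_\kappa(a))}.
\]
A key $\kappa_j$ at depth $j$ determines all earlier keys and signs through the recursion
\begin{equation}\label{eq:chain}
(\kappa_{l},s_{l})=G(\kappa_{l+1}).
\end{equation}
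Let $u_l$ be $c(\kappa_l)$ placed in block $l$, and let $z_{j,\sigma}(\kappa_j)$ be the resulting vector (\ref{eq:z}). With $C_j$ as in (\ref{eq:C}), let $\cX_q$ be the convex hull of $C_0$ and the pieces $\tau z_{j,\sigma}(\kappa)+C_j$, taken over all $j,\sigma,\tau$ and \emph{all} keys $\kappa$.

The two assumptions hold as in the previous proof. There are $4k2^\lambda+1$ pieces, each of Euclidean radius at most $\eta\sqrt k=3\sqrt\lambda$. Lemma~\ref{lem:pieces} gives $V_T=O(\sqrt{\lambda T})$.

\emph{Linear optimization.} Given $g$, consider a best piece of least depth $j$. Suppose that $j\ge1$, and let $\kappa_j$ be its key. We claim that
\begin{equation}\label{eq:corr}
|\ip{g^{(j)}}{c(\kappa_j)}|>\eta|g^{(j)}| .
\end{equation}
Otherwise, by (\ref{eq:value}), the piece $\tau z_{j-1,s_{j-1}}(\kappa_{j-1})+C_{j-1}$ would be at least as good, where this piece is read as $C_0$ if $j=1$.

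In particular $g^{(j)}\ne0$. Define $\omega(a,b)=\lfloor q|g^{(j)}_{a,b}|/|g^{(j)}|\rfloor$. Then $\sum\omega^2\le q^2$, and (\ref{eq:corr}) gives
\[
\sum_a\omega(a,p_{\kappa_j}(a))>q(3\sqrt\lambda-1)\ge q\sqrt{2\lambda}.
\]
So list decoding of block $j$ finds $\kappa_j$. The algorithm decodes every nonzero block, evaluates (\ref{eq:value}) on the pieces of all keys found and on $C_0$, and returns the best point. Only square roots need to be approximated. This proves (a).

\emph{The learner's earnings.} Draw $\kappa_{k+1}$ uniformly, generate the keys and signs by (\ref{eq:chain}), and use the staged adversary. By a hybrid argument over at most $k$ applications of $G$, each pair $(\kappa_j,s_j)$ is indistinguishable from a uniform pair.

Given this pair, a circuit of size polynomial in $\lambda$ can simulate the game to the end of stage $j$. It can also compute the learner's earning in that stage, with $\ip{x_t}{u_j}$ clipped to $[-2,2]$. This earning is at most $2T$ in absolute value, so its expectation changes negligibly if the pair is replaced by a uniform one. For a uniform pair, $s_j$ is independent of $\kappa_j$, and hence of $u_j$ and all earlier stages. Lemma~\ref{lem:guess} then bounds the expected earning in the stage by $\frac38\beta n$.

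Summing over the stages gives (\ref{eq:final}) for large $q$. Therefore $\bbE\Reg_T/V_T=\Omega(\sqrt{q/\lambda})=\Omega(d^{(1-\epsilon)/6})$, which exceeds $d^{1/6-\epsilon}$ for large $q$.
\end{proof}

\subsection{Auxiliary Lemmas}\label{sec:aux}

\begin{lemma}\label{lem:pieces}
Suppose that Assumption~\ref{as:scale} holds and that $\cX$ is the convex hull of $N$ compact convex sets. Let $\|\cdot\|$ be an inner-product norm with $|\ip{x}{y}|\le\|x\|$ for all $x\in\bbR^d$ and $y\in\cY$. If each of the $N$ sets lies within distance $D$ of one of its points, then
\[
V_T\le\big(D+\sqrt{8\log N}\big)\sqrt T .
\]
\end{lemma}

\begin{proof}
On each set, run projected online gradient ascent in the norm $\|\cdot\|$, starting from the given point with step size $D/\sqrt T$. Its regret against that set is at most $D\sqrt T$ \citep{zink}. Average the $N$ resulting actions with exponential weights. The payoffs lie in an interval of length four, so this adds at most $4\sqrt{(T/2)\log N}$ to the regret \citep[Theorem~2.2]{cbl}. A linear function attains its maximum over $\cX$ on one of the $N$ sets, which completes the proof.
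\end{proof}

\begin{lemma}\label{lem:guess}
Let $s$ be a uniform sign and $\beta=1/(8\sqrt n)$. Given $s$, let $\xi_1,\dots,\xi_n$ be independent signs with mean $\beta s$. Let $U$ be independent of $(s,\xi_1,\dots,\xi_n)$. If each $a_i\in[-2,2]$ is a function of $(U,\xi_1,\dots,\xi_{i-1})$, then
\[
\bbE\sum_{i=1}^na_i\xi_i\le\tfrac38\beta n .
\]
\end{lemma}

\begin{proof}
Let $\Delta$ be the total variation distance between the laws of $(\xi_1,\dots,\xi_n)$ given $s=1$ and given $s=-1$. The Kullback--Leibler divergence for one coin is $\beta\log\frac{1+\beta}{1-\beta}\le3\beta^2$. By Pinsker's inequality, $\Delta\le\beta\sqrt{3n/2}\le3/16$. Hence
\[
\bbE[a_i\xi_i]=\beta\,\bbE[sa_i]=\frac\beta2\big(\bbE[a_i\mid s=1]-\bbE[a_i\mid s=-1]\big)\le2\beta\Delta\le\tfrac38\beta .
\]
Summing over $i$ gives the bound.
\end{proof}

\end{document}
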